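\documentclass[11pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fI}{\mathfrak{i}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\J}{\mathrm{J}}
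\newcommand{\Fl}{\mathrm{Fl}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Art}{Art}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[The Kazhdan--Lusztig dimension formula]{The Kazhdan--Lusztig dimension formula for Lie algebras in every residue characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the dimension of affine Springer fibers of regular semisimple Lie algebra elements with no condition on the residue characteristic. In mixed characteristic, we treat every connected reductive group, wildly ramified or not, and every parahoric subgroup. This confirms an expectation of Chi. In equal characteristic, we treat every split group, which extends the formula of Kazhdan--Lusztig and Bezrukavnikov to all primes. In both cases, we show that the fibers are equidimensional at every parahoric level. The proof uses no Kostant section. It rests on an equidimensionality theorem for jets of the Chevalley map, which we derive from the fact that the nilpotent cone has rational singularities in characteristic zero.
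\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Kazhdan and Lusztig \cite{KL} attached an affine Springer fiber to each regular semisimple element of a loop Lie algebra and conjectured a formula for its dimension. Bezrukavnikov \cite{Bez} proved the formula over the complex numbers. It was later extended to residue characteristics prime to the order of the Weyl group, and it is an input to Ng\^o's proof of the fundamental lemma \cite{Ngo}. In all these situations, the centralizer of the element is a tamely ramified torus.

This paper is concerned with small residue characteristics. Let $F$ be a complete discretely valued field with algebraically closed residue field of characteristic $p>0$. Let $G$ be a connected reductive group over $F$, let $P\subset G(F)$ be a parahoric subgroup and let $\fp$ be the Lie algebra of its Bruhat--Tits group scheme. The affine Springer fiber of a regular semisimple element $\gamma\in\Lie G$ is the perfect scheme
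\[
X_{P,\gamma}=\{gP\in G(F)/P\mid \Ad(g^{-1})\gamma\in\fp\}.
\]
For $F$ of characteristic zero, Chi \cite{Chi} found the form that the dimension formula takes for wildly ramified centralizers, in which Artin conductors appear. He proved it under three assumptions: $p$ is not a bad prime for $G$, the adjoint group is a product of Weil restrictions of tamely ramified groups, and $P$ lies in a special parahoric subgroup. Without the third assumption he obtained an upper bound. In \cite[Section 1.2]{Chi}, he stated the expectation that all three can be removed. We prove this, together with its counterpart in the original setting of Kazhdan and Lusztig.

\begin{thm}[Sections \ref{sec:general} and \ref{sec:equal}]\label{thm:main}
Suppose that $F$ has characteristic zero or that $G$ is split. Let $P$ be any parahoric subgroup and let $\gamma$ be regular semisimple, with connected centralizer $T$. If $X_{P,\gamma}$ is nonempty, then all its irreducible components have dimension
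\[
\delta(\gamma):=\frac{d(\gamma)+\Art(G)-\Art(T)}{2}.
\]
Here $d(\gamma)$ is the valuation of the discriminant of $\gamma$, $\Art(T)$ is the Artin conductor of $X^*(T)_\QQ$, and $\Art(G)$ is the Artin conductor of a maximal torus of a Borel subgroup of $G$.
\end{thm}

Equidimensionality was known, under restrictions on $p$, for Iwahori subgroups \cite{KL,Chi} and for hyperspecial subgroups in equal characteristic \cite{Ngo}. For elements of the group, Chi raises the question for general parahoric subgroups \cite[Section 1.3]{Chi}, and He \cite{He} shows that the dimension does not depend on the parahoric subgroup when $p$ is prime to the order of the Weyl group.

The classical proofs find an open orbit of the centralizer by means of a Kostant section over the ring of integers. At bad primes, such a section is not available in general, and neither is a quasi-logarithm that would allow one to pass between the Lie algebra and the group. Even the image of $\fp$ under the Chevalley map $\chi$ need not be a lattice (Example \ref{ex:pgl2}). We show that the fibers of $\chi$ on jets behave well all the same.

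\begin{thm}[Theorem \ref{thm:jets}]\label{thm:jets-intro}
Suppose that $F$ has characteristic zero and that $G$ is adjoint and absolutely simple, of absolute rank $r$. Scale $\chi$ so that it is defined over the valuation ring $\cO$ on $\fp$. For each sufficiently large $m$, all irreducible components of all fibers of
\[
\chi_m\colon\fp/\varpi^m\fp\to(\cO/\varpi^m)^r
\]
have the same dimension.
\end{thm}

For large $p$, flatness of such maps was proved by Bouthier--Kazhdan--Varshavsky \cite{BKV} in equal characteristic and by Nissan--Varshavsky \cite{NV} in mixed characteristic. Our argument is local and has four steps.
\begin{enumerate}
\item A geometric form of the Weyl integration formula compares $X_{P,\gamma}$ with a fiber of $\chi_m$. As in \cite{Chi}, the Artin conductor enters through a theorem of Chai--Yu \cite{CY}.
\item Multiplication by Teichm\"uller representatives contracts $\fp/\varpi^m\fp$ to the origin, so the fiber over zero is the largest one. Musta\c{t}\u{a}'s theorem \cite{Mus} shows that the part of this fiber near the singularities of the nilpotent cone is negligible. The rest can be compared with the fiber through a diagonal element. This step is modeled on the relation between rational singularities and $p$-adic volumes found by Aizenbud--Avni \cite{AA}. It uses the nilpotent cone only over $F$, which is why $p$ plays no role.
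\item A direct computation shows that the general fiber attains the resulting bound.
\item The case of equal characteristic follows by approximating $F$ with fields of characteristic zero, following the principle of close fields \cite{Del}. See Bartling--Ito \cite{BI} for a study of affine Springer fibers over close fields.
\end{enumerate}

Two related problems are left aside. We do not treat nonsplit groups in equal characteristic, and we do not treat affine Springer fibers of elements of $G(F)$.

\subsection*{Notation}
We write $\cO$, $\varpi$ and $k$ for the valuation ring, a uniformizer and the residue field of $F$. The valuation $v$ satisfies $v(\varpi)=1$ and is extended to $\overline F$. For lattices $L,L'$ in an $F$-vector space, we put $[L:L']=\length(L/L\cap L')-\length(L'/L\cap L')$.

All $k$-schemes are perfect, except for special fibers of $\cO$-schemes, and we identify constructible subsets with their sets of $k$-points. For a perfect $k$-algebra $R$, let $W_\cO(R)$ be $W(R)\otimes_{W(k)}\cO$ or $R[[\varpi]]$, according as $F$ has characteristic zero or $p$. For an $\cO$-scheme $\cX$ of finite type, the jet space $\J_m\cX$ is the perfect scheme $R\mapsto\cX(W_\cO(R)/\varpi^m)$. We regard lattices as affine spaces over $\cO$.

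Since $k$ is algebraically closed, $H^1(F,T)=0$ for every torus $T$, and $G$ is quasi-split. We fix a maximal split torus $S$ whose apartment contains the facet of $P$. Its centralizer $T_0$ is a maximal torus, and $\Art(G)=\Art(T_0)$. We write $\fg$ for the Lie algebra of $G$, $\cG$ for the group scheme of $P$ \cite{BT}, and $K_n$ for the kernel of $P\to\cG(\cO/\varpi^n)$. For a torus $T$ with Lie algebra $\ft$, we write $\cT$ for its connected N\'eron model and put $\ft^\circ=\Lie\cT$. Thus $\fp=\ft_0^\circ\oplus\bigoplus_a\fp_a$, where $a$ runs over the roots of $S$.

\section{Affine Springer fibers}

In this section, $F$ has arbitrary characteristic.

\subsection{Definitions and finiteness}

The set $G(F)/P$ is the set of $k$-points of the affine flag variety $\Fl_P$, which is an increasing union of perfections of projective varieties \cite{PR,Zhu,BS}.

\begin{defn}
An element $\gamma\in\fg$ is \emph{regular semisimple} if it lies in the Lie algebra of a maximal torus $T$ and $d\alpha(\gamma)\ne0$ for every absolute root $\alpha$ of $T$. Then $T$ is the connected centralizer of $\gamma$, and we put $d(\gamma)=\sum_\alpha v(d\alpha(\gamma))$. The \emph{affine Springer fiber} $X_{P,\gamma}$ is the closed subset of $\Fl_P$ defined by $\Ad(g^{-1})\gamma\in\fp$.
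\end{defn}

\begin{lem}\label{lem:iwahori}
Let $I\subset P$ be an Iwahori subgroup, with group scheme $\cI$ and Lie algebra $\fI$. Every element of $\fp$ is $P$-conjugate to an element of $\fI$.
\end{lem}

\begin{proof}
The group scheme $\cI$ is the dilatation of $\cG$ along a Borel subgroup of $\cG_k$, since both are smooth affine models with the same $\cO$-points. So $\fI$ is the preimage of a Borel subalgebra of $\Lie\cG_k$. The Borel subalgebras cover $\Lie\cG_k$ by \cite[Proposition 14.25]{Bor}.
\end{proof}

We metrize buildings using $v$ and a fixed norm on the absolute cocharacter space that is invariant under the automorphisms of the root system. Let $x_P$ be the barycenter of the facet of $P$. The next lemma is a uniform version of a finiteness statement in \cite{KL}.

\begin{lem}\label{lem:bounded}
Suppose that $G$ is adjoint. Let $\Lambda\subset T(F)$ be the group of elements $\mu(\varpi)$, where $\mu$ is a cocharacter of $T$ defined over $F$. There is a constant $\rho$, depending only on the absolute root system and on $d(\gamma)$, such that for all $gP,g'P\in X_{P,\gamma}$ there is $t\in\Lambda$ with $\dist(gx_P,tg'x_P)\le\rho$.
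\end{lem}

\begin{proof}
Choose a finite Galois extension $L/F$ that splits $T$ and over which $x_P$ becomes a hyperspecial vertex. Then $\gamma$ lies in the parahoric Lie algebra of $G_L$ at $x=gx_P$. Let $\mathcal A$ be the apartment of $T_L$ and let $U$ be the unipotent radical of a Borel subgroup containing $T_L$. By the Iwasawa decomposition, $x=ux_0$ with $u\in U(L)$ and $x_0\in\mathcal A$. The element $\Ad(u^{-1})\gamma\in\gamma+\Lie U$ is integral for the Chevalley model at $x_0$. In particular, $0\le v(d\alpha(\gamma))\le d(\gamma)$ for all $\alpha$.

By induction on the height of roots, the map $U\to\Lie U$, $u\mapsto\Ad(u^{-1})\gamma-\gamma$, has an inverse given by universal polynomials with coefficients in $\ZZ[d\alpha(\gamma)^{\pm1}]_\alpha$. So the root coordinates of $u$ have valuation at least $-Cd(\gamma)$, where $C$ depends only on the root system. This bounds $\dist(x,x_0)$, and hence $\dist(x,\mathcal A)$.

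The point of $\mathcal A$ nearest to $x$ is fixed by $\Gal(L/F)$. The fixed points in $\mathcal A$ form an affine space on which $\Lambda$ acts cocompactly by translations. The covering radius is bounded, because the root system has only finitely many groups of automorphisms. Applying this to both $g$ and $g'$ proves the lemma.
\end{proof}

Thus, for adjoint $G$, the fiber $X_{P,\gamma}$ is the locally finite union of the $\Lambda$-translates of one projective closed subset.

\subsection{Reduction to simple groups}

\begin{lem}\label{lem:reduction}
It suffices to prove Theorem \ref{thm:main} when $G$ is adjoint and absolutely simple and $k$ is uncountable.
\end{lem}

\begin{proof}
All objects are compatible with extensions of $k$, so we may enlarge $k$.

Let $\pi\colon G\to G_{\ad}$ be the adjoint quotient. The map $\Fl_P\to\Fl_{P_{\ad}}$ sends each connected component bijectively onto a connected component. It does so isomorphically, since both are perfect and ind-projective. The preimage $X^+$ of $X_{P_{\ad},d\pi(\gamma)}$ is defined by $\Ad(g^{-1})\gamma\in\fp^+$, where
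\[
\fp^+:=d\pi^{-1}(\fp_{\ad})=\ft^+\oplus\bigoplus_a\fp_a,\qquad\ft_0^\circ\subset\ft^+\subset\ft_0.
\]
The group $P$ is generated by $\cT_0(\cO)$, which fixes $\ft^+$, and by elements $u$ of root groups. For $z\in\ft^+$, the element $\Ad(u)z-z$ lies in $\fp^+$ and in a sum of root spaces, hence in $\fp$. So $P$ acts trivially on $\fp^+/\fp$. Therefore $gP\mapsto\Ad(g^{-1})\gamma\bmod\fp$ is a morphism from $X^+$ to $\fg/\fp$, an increasing union of affine spaces. It is locally constant, as the irreducible components of $X^+$ are projective. Hence $X_{P,\gamma}$ is open and closed in $X^+$. Neither $d(\gamma)$ nor $\Art(G)-\Art(T)$ changes on passing to $G_{\ad}$.

Finally, $G_{\ad}$ is a product of groups $\operatorname{Res}_{F'/F}G'$ with $G'$ absolutely simple. Passing from $G'$ to its Weil restriction changes neither the affine Springer fiber nor $d(\gamma)$. It adds the same multiple of the discriminant exponent of $F'/F$ to $\Art(G)$ and to $\Art(T)$.
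\end{proof}

\subsection{Diagonal elements}

The following computation goes back to \cite[Section 5]{KL}.

\begin{lem}\label{lem:diagonal}
If $\gamma\in\ft_0^\circ$ is regular semisimple, then $\dim X_{P,\gamma}\le d(\gamma)/2=\delta(\gamma)$.
\end{lem}

\begin{proof}
Let $T_0U$ be a Borel subgroup. We have $G(F)=U(F)N_G(S)(F)P$. After replacing $P$ with its conjugates under $N_G(S)(F)$, it suffices to bound the dimension of
\[
Z=\{u\in U(F)/(U(F)\cap P)\mid\Ad(u^{-1})\gamma\in\fp\}.
\]
Let $U=U_1\supset U_2\supset\cdots$ be the filtration by the height of relative roots. We identify the vector group $V_i=U_i/U_{i+1}$ with its Lie algebra. By the description of root group schemes in \cite[4.3]{BT}, the image of $U_i(F)\cap P$ in $V_i$ is the lattice $\fp_i=\bigoplus_{\operatorname{ht}a=i}\fp_a$.

Let $Z_i$ be the image of $Z$ modulo $U_i(F)$. Two points of $Z$ with the same image in $Z_i$ have representatives $u$ and $ux$ with $x\in U_i(F)$. The difference $\Ad((ux)^{-1})\gamma-\Ad(u^{-1})\gamma$ lies in $\fp\cap\Lie U_i$, and its image in $V_i$ is $[\gamma,\bar x]$. So each fiber of $Z_{i+1}\to Z_i$ embeds in $(\ad\gamma)^{-1}\fp_i/\fp_i$, which has dimension $v(\det(\ad\gamma\mid V_i))$. These numbers add up to $d(\gamma)/2$.
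\end{proof}

\section{Jets of the Chevalley map}\label{sec:jets}

In Sections \ref{sec:jets} to \ref{sec:general}, we assume that $F$ has characteristic zero, that $G$ is adjoint and absolutely simple, and that $k$ is uncountable. We put $N=\dim G$, $r=\dim T_0$ and $e=N-r$.

\subsection{Statement}

Choose homogeneous generators $f_1,\dots,f_r$ of $F[\fg]^G$, scaled to have coefficients in $\cO$ with respect to a basis of $\fp$. They define $\chi\colon\fp\to\cO^r$ and $\chi_m\colon\J_m\fp\to\J_m\cO^r$. Over $F$, the fiber of $\chi$ through a regular semisimple element is its orbit $G/T$, and $\chi$ is smooth along this fiber \cite{Kos}.

For a maximal torus $T$, the Jacobian determinant of $\chi|_\ft$ with respect to a basis of $X_*(T)$ is $c_\chi\prod_{\alpha>0}d\alpha$. The constant $c_\chi\in\overline F^\times$ is independent of $T$ up to sign. We put
\[
\varepsilon:=v(c_\chi)+\Art(G)/2.
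\]

\begin{thm}\label{thm:jets}
There is $m_0$ such that for every $m\ge m_0$, every irreducible component of every fiber of $\chi_m$ has dimension $me+\varepsilon$.
\end{thm}

The statement is insensitive to extensions of $k$, so it implies Theorem \ref{thm:jets-intro}. Its proof will be completed in Section \ref{sec:general}.

\begin{example}\label{ex:pgl2}
Let $p=2$ and $\fp=\mathfrak{pgl}_2(\cO)$. We may take $\chi=b^2+4xy$. The image consists of the elements of $\cO$ that are squares modulo $4$. It contains $1$ but not $\varpi$, and it has codimension $\varepsilon=v(2)$. In particular, $\chi_m$ is not flat for large $m$.
\end{example}

We use the following theorem of Chai--Yu and de Shalit \cite[Theorems 11.3 and 12.1]{CY}: if $L/F$ splits $T$, then the determinant of the inclusion $\ft^\circ\otimes\cO_L\subset X_*(T)\otimes\cO_L$ has valuation $\Art(T)/2$. For regular semisimple $\gamma\in\ft$, it gives
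\begin{equation}\label{eq:CY}
[\cO^r:d\chi_\gamma(\ft^\circ)]=v(c_\chi)+\frac{d(\gamma)+\Art(T)}2=d(\gamma)+\varepsilon-\delta(\gamma).
\end{equation}
We also use Hensel's lemma in the following form.

\begin{lem}\label{lem:hensel}
Let $\varphi\in\cO[[x_1,\dots,x_a]]^b$. Suppose that the cokernel of $d\varphi_0\colon\cO^a\to\cO^b$ has finite length $j<n$, and put $B=\varpi^n\cO^a$. Then $\varphi(B)=\varphi(0)+d\varphi_0(B)$. For $m\ge n+j$, every nonempty fiber of $B/\varpi^m\cO^a\to(\cO/\varpi^m)^b$ has dimension $(m-n)(a-b)+j$.
\end{lem}

\begin{proof}
In suitable bases, $\varphi_i(\varpi^nz)=\varphi_i(0)+\varpi^{n+j_i}(z_i+\varpi q_i(z))$, where $\sum j_i=j$ and the $q_i$ are restricted power series. Replacing $z_i$ with $z_i+\varpi q_i(z)$ for $i\le b$ is an automorphism of the unit ball, and it makes $\varphi$ affine linear.
\end{proof}

\subsection{Relating affine Springer fibers with jets}

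Fix a regular semisimple element $\gamma\in\fp$ with centralizer $T$, and put $X=X_{P,\gamma}$. Let $\cY\subset\fp$ be the $\cO$-scheme defined by $\chi=\chi(\gamma)$. Then $Y_m:=\J_m\cY$ is the fiber of $\chi_m$ through $\gamma$.

\begin{prop}\label{prop:compare}
For every sufficiently large $m$, one can attach to each $T(F)$-stable open or closed subset $Z\subset X$ a constructible subset $Y_m^Z\subset Y_m$ with the following properties.
\begin{enumerate}
\item We have $Y_m^X=Y_m$ and $Y_m^{X\setminus Z}=Y_m\setminus Y_m^Z$.
\item If $Z$ is nonempty, then so is $Y_m^Z$, and $\dim Y_m^Z-(me+\varepsilon)=\dim Z-\delta(\gamma)$.
\item If $Z$ is closed, then so is $Y_m^Z$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of (1) and (2)]
Since $H^1(F,T)=0$, the set $\cY(\cO)$ consists of the elements $\Ad(g^{-1})\gamma$ with $gP\in X$. By Lemma \ref{lem:bounded}, we may take $g$ in a fixed bounded subset of $G(F)$. For $y\in\cY(\cO)$, let $T_y$ be its centralizer and let $\fq_y=[\fg,y]$. Then $\fg=\ft_y\oplus\fq_y$ and $\fq_y=\ker d\chi_y$. Put
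\[
i(y)=[\ft_y^\circ:\fp\cap\ft_y],\qquad l(y)=[\fp\cap\fq_y:[\fp,y]],\qquad j(y)=[\cO^r:d\chi_y(\fp)].
\]
Let $\fp'$ and $\fp''$ be the projections of $\fp$ to $\ft_y$ and $\fq_y$. Then
\[
l(y)=d(\gamma)-[\fp'':\fp\cap\fq_y],\qquad j(y)=[\cO^r:d\chi_y(\ft_y^\circ)]+i(y)-[\fp':\fp\cap\ft_y].
\]
Since $\fp'/(\fp\cap\ft_y)\cong\fp''/(\fp\cap\fq_y)$, equation \eqref{eq:CY} gives
\begin{equation}\label{eq:index}
i(y)+l(y)=j(y)+\delta(\gamma)-\varepsilon.
\end{equation}

There is an integer $c>0$ such that the following hold for all $y\in\cY(\cO)$ and all $n$ larger than a bound independent of $y$.
\begin{itemize}
\item[(a)] We have $j(y)\le c$ and $l(y)\le c$.
\item[(b)] Every element of $\cY(\cO)$ congruent to $y$ modulo $\varpi^n$ is $K_{n-c}$-conjugate to $y$.
\item[(c)] The $T_y(F)$-orbit of the base point in $G(F)/K_n$ has dimension $nr+i(y)$.
\item[(d)] If $A$ is a $\varpi$-adically complete flat $\cO$-algebra and $m>2c$, then every point of $\cY(A/\varpi^m)$ is congruent modulo $\varpi^{m-c}$ to a point of $\cY(A)$.
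\end{itemize}
Indeed, (a) follows from the boundedness of $g$. For $y=\gamma$, (b) is the implicit function theorem for the smooth map $G\to\cY_F$, and conjugation by $g$ changes $c$ by a bounded amount. For (c), note that for large $n$ we have $T_y(F)\cap K_n=\exp(\varpi^n(\fp\cap\ft_y))$, while the $n$-th congruence subgroup of $\cT_y(\cO)$ is $\exp(\varpi^n\ft_y^\circ)$ and has codimension $nr$. For (d), since $d\chi$ is surjective on the affine scheme $\cY_F$, there is a matrix $Q$ of polynomials over $\cO$ with $d\chi\cdot Q\equiv\varpi^c$ modulo the ideal of $\cY$. Given a lift $x\in\fp\otimes A$ of the point, we solve $\chi(x+\varpi^{m-c}Q(x)z)=\chi(\gamma)$ for $z\in A^r$ by successive approximation.

Fix a large $n>2c$ and let $m\ge2n$. Let $\widetilde X\subset G(F)/K_n$ be the preimage of $X$. It is a torsor over $X$ under $\J_n\cG$, which has dimension $nN$. Consider
\[
\widetilde X\xrightarrow{\ \alpha\ }\J_n\fp\xleftarrow{\ \beta\ }Y_m,
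\]
where $\alpha(gK_n)=\Ad(g^{-1})\gamma$ and $\beta$ is the truncation. By (d), both maps have as image the reduction of $\cY(\cO)$. Let $Z_n$ be the image under $\alpha$ of the preimage of $Z$. It is constructible, because $\alpha$ is $\Lambda$-invariant. We define $Y_m^Z:=\beta^{-1}(Z_n)$. By (b), each fiber of $\alpha$ lies over a single $T(F)$-orbit in $X$. This proves (1).

By Lemma \ref{lem:hensel}, the fiber of $\beta$ over $y$ has dimension $(m-n)e+j(y)$. The fiber of $\alpha$ over $y$ is isomorphic to $H/K_n$, where
\[
H=\{h\in G(F)\mid\Ad(h^{-1})y\in y+\varpi^n\fp\}.
\]
By (b), the image of $H/K_n\to G(F)/K_{n-c}$ is the $T_y(F)$-orbit of the base point, of dimension $(n-c)r+i(y)$. The fibers of this map are isomorphic to
\[
(H\cap K_{n-c})/K_n\cong\{\xi\in\varpi^{n-c}\fp/\varpi^n\fp\mid[\xi,y]\in\varpi^n\fp\},
\]
which has dimension $cr+l(y)$ by (a). By \eqref{eq:index}, the fiber of $\alpha$ therefore has dimension $nr+j(y)+\delta(\gamma)-\varepsilon$.

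Let $Z_{n,j}\subset Z_n$ be the constructible subset on which $j(y)=j$, and put $D=\max_j(\dim Z_{n,j}+j)$. We have shown that
\[
\dim Z+nN=D+nr+\delta(\gamma)-\varepsilon,\qquad\dim Y_m^Z=D+(m-n)e.
\]
Eliminating $D$ gives (2).
\end{proof}

For (3), we need to lift specializations. Let $R$ be the perfection of $k[[s]]$, a strictly henselian valuation ring. Sending $s^{1/p^i}$ to its Teichm\"uller representative identifies $W_\cO(R)$ with the $\varpi$-adic completion of $\bigcup_i\cO[[s^{1/p^i}]]$.

\begin{lem}\label{lem:torsor}
Every $T$-torsor over $\cO[[s]][1/\varpi]$ becomes trivial over $B:=W_\cO(R)[1/\varpi]$.
\end{lem}

\begin{proof}
Let $L/F$ split $T$, and put $T'=\operatorname{Res}_{L/F}T_L$ and $T''=T'/T$. Since $\cO_L[[s]]$ is factorial, the induced $T'$-torsor is trivial. So it suffices to show that $T'(B)\to T''(B)$ is surjective.

For any torus, the Kottwitz homomorphism identifies $T(F)/\cT(\cO)$ with the Galois coinvariants of $X_*(T)$; see \cite[Section 7]{Kot} and the appendix to \cite{PR}. In particular, the affine flag variety of $T''$ is discrete, and so $T''(B)=T''(F)\cdot\cT''(W_\cO(R))$. The map $T'(F)\to T''(F)$ is surjective. Since taking coinvariants is right exact, $\cT'(\cO)\to\cT''(\cO)$ is surjective as well. Hence $\J_n\cT'\to\J_n\cT''$ is a surjection of perfect algebraic groups for every $n$. Its kernel is the perfection of a smooth group, so it is surjective on $R$-points. It remains to lift the points of $\cT''(W_\cO(R))$ that are trivial modulo $\varpi^n$ for one large $n$. This follows by successive approximation, as $T'\to T''$ is smooth.
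\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:compare} (3)]
Since $Y_m^Z$ is constructible, it suffices to show that if the generic point of $x\in Y_m(R)$ lies in $Y_m^Z$, then so does its closed point. After replacing $s$ with some $s^{1/p^i}$, the point $x$ comes from $\cY(\cO[[s]]/\varpi^m)$. By (d), it agrees modulo $\varpi^n$ with a point $y\in\cY(\cO[[s]])$. The pullback of $G\to\cY_F$ along $y$ is a $T$-torsor. By Lemma \ref{lem:torsor}, we have $y=\Ad(g^{-1})\gamma$ for some $g\in G(B)$.

Thus $g$ defines an $R$-point of $\widetilde X$ with $\alpha(g)=\beta(x)$. The set $\alpha^{-1}(Z_n)$ is the preimage of $Z$, so it is closed. It contains the generic point of $g$, hence also the closed point. So the closed point of $x$ lies in $Y_m^Z$.
\end{proof}

\section{The fiber over zero}

\subsection{Jets near the singularities of the nilpotent cone}

Let $\fa=(f_1,\dots,f_r)\subset\cO[\fp]$, and let $\fb$ be generated by $\fa$ and the $r\times r$ minors of $d\chi$. Let $\omega$ be a translation-invariant generator of $\Omega^N_{\fp/\cO}$.

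\begin{defn}
A \emph{smooth valuation} is a valuation $w$ of the function field of $\fg$ obtained as follows: $\cX\to\fp$ is a birational morphism from a smooth $\cO$-scheme, and $w$ is the order along a component of the special fiber of $\cX$. We write $w(\omega)$ for the order along this component of the pullback of $\omega$ to $\Omega^N_{\cX/\cO}$.
\end{defn}

\begin{lem}\label{lem:lc}
There are constants $\eta>0$ and $C$ such that every smooth valuation $w$ satisfies
\[
w(\omega)\ge r\,w(\fa)+\eta\,w(\fb)-C.
\]
\end{lem}

\begin{proof}
Over $\overline F$, the ideal $\fa$ defines the nilpotent cone. This is a normal complete intersection of codimension $r$ \cite{Kos} with rational singularities \cite{Hes}, and $\fb$ defines its singular locus. For such a subvariety, \cite[Theorems 0.1 and 2.1]{Mus} show that the pair $(\fg,\fa^r)$ is log canonical, and that divisors centered in the singular locus have positive log discrepancy. Hence $(\fg,\fa^r\fb^\eta)$ is log canonical for some $\eta>0$.

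Let $V\to\fg$ be a projective log resolution of $\fa\fb$ over $F$. We cover $V$ with finitely many affine charts with \'etale coordinates $z_1,\dots,z_N$ in which
\[
\omega=u\prod_iz_i^{k_i}\cdot\frac{dz_1}{z_1}\wedge\dots\wedge\frac{dz_N}{z_N},\qquad
\fa=\Bigl(\prod_iz_i^{a_i}\Bigr),\qquad\fb=\Bigl(\prod_iz_i^{b_i}\Bigr),
\]
where $u$ is a unit and $k_i\ge ra_i+\eta b_i$. On each chart, consider the following finite set of regular functions: $u$, the $z_i$, and coefficients expressing the last two monomials in terms of the generators of $\fa$ and $\fb$.

There is $C_0$ such that for every $w$, on at least one chart, all these functions satisfy $w\ge-C_0$. To see this, embed $V$ in $\fg\times\mathbb P^q$ and take charts of the form $\{h\ne0\}$, with $h$ homogeneous in the projective coordinates. Normalize these coordinates so that their least $w$-value is zero. The coordinates of $\fp$ have $w\ge0$. By the Nullstellensatz, a power of each projective coordinate is a fixed combination of the $h$'s. So $\min_hw(h)$ is bounded above, and a chart attaining the minimum has the required property.

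Each $z_i$ is a power of $\varpi$ times a unit at the generic point of the component defining $w$. So $dz_i/z_i$ is regular there, and $w(\omega)\ge w(u)+\sum_ik_iw(z_i)$. Since $k_i-ra_i-\eta b_i\ge0$, the lemma follows from the lower bounds on the chosen functions.
\end{proof}

The passage from jets to valuations in the next proof is an analog of the one in \cite{ELM}.

\begin{lem}\label{lem:tail}
For $1\le\nu\le m$, the subset of $\J_m\fp$ on which $\fa$ vanishes modulo $\varpi^m$ and $\fb$ vanishes modulo $\varpi^\nu$ has dimension at most $me-\eta\nu+C$.
\end{lem}

\begin{proof}
Let $Z$ be an irreducible component of this subset, of codimension $\kappa$ in $\J_m\fp$. Let $x\in\fp\otimes W_\cO(k')$ be the generic point of the preimage of $Z$ in $\varprojlim_M\J_M\fp$, where $k'$ is a perfect field.

We construct smooth $\cO$-schemes $\fp=\cX_0\leftarrow\cX_1\leftarrow\cdots$ to which $x$ lifts. Let $C_i$ be the reduced closure of the reduction of $x$ in the special fiber of $\cX_i$, and let $c_i$ be its codimension there. Shrink $\cX_i$ so that $C_i$ is smooth, and let $\cX_{i+1}$ be the dilatation along $C_i$. By \cite[3.2]{BLR}, it is smooth and $x$ lifts to it. The Jacobian determinant of $\cX_i\to\fp$ is a unit times $\varpi^{\sigma}$, where $\sigma=c_0+\dots+c_{i-1}$.

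Take $n>\sigma$ and $M\ge\max(2n,m)$. By Lemma \ref{lem:hensel}, each fiber of $\J_M\cX_i\to\J_n\cX_i$ has image of dimension $(M-n)N-\sigma$ in $\J_M\fp$. So the image of $\J_M\cX_i$ has codimension at least $\sigma$. It contains the generic point of the preimage of $Z$. Hence $\sigma\le\kappa$.

It follows that $c_i=0$ for some $i$. Then $C_i$ is a component of the special fiber, and it defines a smooth valuation $w$ with $w(\omega)=\sigma\le\kappa$. The point $x$ gives a local homomorphism from the valuation ring of $w$ to $W_\cO(k')$, and $\varpi$ is a uniformizer of both rings. Therefore $w(\fa)\ge m$ and $w(\fb)\ge\nu$. Lemma \ref{lem:lc} gives $\kappa\ge rm+\eta\nu-C$.
\end{proof}

\subsection{The upper bound}

\begin{prop}\label{prop:upper}
For all sufficiently large $m$, every fiber of $\chi_m$ has dimension at most $me+\varepsilon$.
\end{prop}

\begin{proof}
For $x\in\J_m\fp$, the map $z\mapsto[z]x$ is a morphism from the perfect affine line that sends $0$ to $0$. Since the $f_i$ are homogeneous, multiplication by $[z]$ with $z\ne0$ permutes the fibers of $\chi_m$. By upper semicontinuity, the local dimension at $x$ of the fiber through $x$ is at most $\dim\chi_m^{-1}(0)$. So it suffices to treat the fiber over zero.

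Fix $\nu\ge1$ with $C-\eta\nu\le\varepsilon$, and let $m\ge2\nu$. For $x\in\fp$, let $j(x)$ be the length of the cokernel of $d\chi_x\colon\fp\to\cO^r$, that is, the least valuation of an $r\times r$ minor. By Lemma \ref{lem:tail}, the part of $\chi_m^{-1}(0)$ on which $j\ge\nu$ has dimension at most $me+\varepsilon$.

For the remaining part, fix a regular semisimple element $\gamma_0\in\varpi^{2\nu}\ft_0^\circ$, so that $\chi(\gamma_0)\in\varpi^{2\nu}\cO^r$. Consider a ball $B=x+\varpi^\nu\fp$ with $j(x)<\nu$. By Lemma \ref{lem:hensel}, the set $\chi(B)$ is stable under translation by $\varpi^{2\nu}\cO^r$. So the image of $B$ in $\J_m\fp$ meets the fiber over $0$ if and only if it meets the fiber over $\chi(\gamma_0)$. In that case, both intersections have dimension $(m-\nu)e+j(x)$.

Thus the parts of these two fibers on which $j<\nu$ have the same image in $\J_\nu\fp$ and the same fiber dimensions over it. Hence they have the same dimension. For large $m$, Proposition \ref{prop:compare} and Lemma \ref{lem:diagonal} show that the fiber over $\chi(\gamma_0)$ has dimension at most $me+\varepsilon$.
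\end{proof}

\section{The general fiber}\label{sec:general}

\subsection{The lower bound}

\begin{prop}\label{prop:lower}
For all sufficiently large $m$, the general fiber of $\chi_m$ over its image has dimension at least $me+\varepsilon$.
\end{prop}

\begin{proof}
The assertion depends only on the dimension of the image. By Lemma \ref{lem:iwahori}, we may therefore assume that $P$ is an Iwahori subgroup, keeping the same $\chi$. We will find $\gamma\in\fp$ that lies in a general fiber for every $m$ and satisfies $\delta(\gamma)=0$. Since $\dim X_{P,\gamma}\ge0$, the assertion then follows from Proposition \ref{prop:compare}.

Let $\Psi$ be the set of relative roots that lie in $pX^*(S)$. As $G$ is adjoint, the simple relative roots form a basis of $X^*(S)$. Every indivisible root is conjugate to a simple one. So $\Psi$ is empty, unless $p=2$ and $G$ is a unitary group in an odd number of variables. In that case $\Psi$ consists of the divisible roots. Their root spaces are one-dimensional, and they correspond to Galois-fixed absolute roots $\pm\beta_1,\dots,\pm\beta_n$, with the $\beta_i$ pairwise strongly orthogonal. We put $n=0$ if $\Psi$ is empty.

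Each $\beta_i$ gives a homomorphism $\mathrm{SL}_2\to G$ over $F$, under which $P$ pulls back to an Iwahori subgroup. By \cite[4.3]{BT}, we can choose $\mathfrak{sl}_2$-triples $(E_i,\beta_i^\vee,E_i')$ such that
\[
\fh:=\ft_0^\circ\oplus\bigoplus_{a\in\Psi}\fp_a=\ft_0^\circ\oplus\bigoplus_{i=1}^n(\cO E_i\oplus\varpi\cO E_i').
\]
Choose $z_0\in X_*(S)\otimes\cO$ such that $da(z_0)$ is a unit for all $a\notin\Psi$. The conjugation map $\cG\times\fh\to\fp$ is smooth at $(1,z_0)$. So the $P$-conjugates of $\J_m\fh$ are dense in $\J_m\fp$.

Let $U_m\subset\J_m\fp$ be the preimage of a dense open subset of the closure of the image, over which all fibers have the general dimension. It is open, dense and $P$-stable, so it meets $\J_m\fh$. Since $k$ is uncountable, there is an element
\[
\gamma=z+\sum_i(y_iE_i+y_i'E_i')\in\fh\qquad(z\in\ft_0^\circ)
\]
that lies in every $U_m$ and satisfies two further nonempty open conditions: $v(y_iy_i')=1$ for all $i$, and $d\alpha(z)$ is a unit for every absolute root $\alpha$ other than the $\pm\beta_i$.

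Put $b_i=d\beta_i(z)\in\cO$ and $Q_i(X)=X^2+b_iX-y_iy_i'$. Let $\mu_i\in\overline F$ be a root of $Q_i$ with $v(\mu_i)>0$. Using the commuting subgroups attached to the $\beta_i$, we can conjugate $\gamma$ over $\overline F$ to $z+\sum_i\mu_i\beta_i^\vee$. On this element, $d\beta_i$ takes the value $b_i+2\mu_i$, and the roots other than the $\pm\beta_i$ take unit values. So $\gamma$ is regular semisimple and
\[
d(\gamma)=\sum_iv(\operatorname{disc}Q_i).
\]
The Galois action on $X^*(T)_\QQ$ differs from that on $X^*(T_0)_\QQ$ only on the lines $\QQ\beta_i$. On these, the trivial character is replaced by the character of the quadratic algebra $F[X]/(Q_i)$. Each $Q_i$ is Eisenstein or is separable modulo $\varpi$. So $\cO[X]/(Q_i)$ is the maximal order, and this character has conductor $v(\operatorname{disc}Q_i)$. Therefore $\Art(T)-\Art(G)=d(\gamma)$, that is, $\delta(\gamma)=0$.
\end{proof}

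\subsection{Completing the proof in mixed characteristic}

\begin{proof}[Proof of Theorem \ref{thm:jets}]
Since $\J_m\fp$ is irreducible, every component of every fiber has dimension at least that of the general fiber. The theorem follows from Propositions \ref{prop:upper} and \ref{prop:lower}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} for $F$ of characteristic zero]
By Lemma \ref{lem:reduction}, we may keep the assumptions of Section \ref{sec:jets}. After conjugation, we may assume that $\gamma\in\fp$. Theorem \ref{thm:jets} and Proposition \ref{prop:compare} give $\dim X=\delta(\gamma)$.

Let $Z$ be the union of the components of $X$ of dimension $\delta(\gamma)$. It is closed and $T(F)$-stable. Suppose that $X\setminus Z$ is nonempty. By Proposition \ref{prop:compare}, the set $Y_m^{X\setminus Z}$ is nonempty and open in $Y_m$. By Theorem \ref{thm:jets}, it has dimension $me+\varepsilon$. So $\dim(X\setminus Z)=\delta(\gamma)$, which contradicts the definition of $Z$.
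\end{proof}

\section{Split groups in equal characteristic}\label{sec:equal}

Now let $F=k((\varpi))$, and let $G$ be a split adjoint simple group, regarded as a group scheme over $\ZZ$ with Lie algebra $\fg$. We may assume that $P$ contains the standard Iwahori subgroup $I\subset G(\cO)$. Conjugating $\gamma$ moves any given point of $X_{P,\gamma}$ to the base point. By Lemmas \ref{lem:iwahori} and \ref{lem:reduction}, it thus suffices to show that for $\gamma\in\fI$, the local dimension of $X_{P,\gamma}$ at the base point is $\delta(\gamma)$.

For $M\ge1$, put $\cO'=W(k)[\varpi]/(\varpi^M-p)$, and let $F'$ be its fraction field. For every perfect $k$-algebra $R$, we have
\[
W_{\cO'}(R)/\varpi^M=R[\varpi]/(\varpi^M)=W_\cO(R)/\varpi^M.
\]
Let $P'\subset G(F')$ be the standard parahoric subgroup of the same type as $P$. Let $\gamma'\in\fg(\cO')$ be a lift of $\gamma$ modulo $\varpi^M$.

\begin{lem}\label{lem:close}
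For $M$ large enough, $\gamma'$ is regular semisimple, $d(\gamma')=d(\gamma)$ and $\delta(\gamma')=\delta(\gamma)$.
\end{lem}

\begin{proof}
Let $\Delta\in\ZZ[\fg]$ be the coefficient of $X^r$ in $\det(X-\ad x)$, where $r$ is the rank. The regular semisimple locus is $\{\Delta\ne0\}$, and $d(\gamma)=v(\Delta(\gamma))$. This gives the first two assertions for $M>d(\gamma)$.

It remains to compare the Artin conductors. Conjugation defines a finite \'etale torsor $V=G/T_0\times\ft_0^{\mathrm{rs}}\to\fg^{\mathrm{rs}}$ under the Weyl group $W$. Its fiber at $\gamma$ gives the Galois action on $X^*(T)$. By Artin's induction theorem, the character of $X^*(T_0)_\QQ$ is a rational combination of permutation characters of $W$. The conductor of a permutation representation is the discriminant exponent of the corresponding \'etale algebra. So it suffices to show, for each subgroup $H\subset W$, that the fibers of $V/H$ at $\gamma$ and $\gamma'$ have the same discriminant exponent.

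The algebra of the fiber at $\gamma$ is spanned over $F$ by functions on $V/H$ that are integral over $\ZZ[\fg]$. Since $\mathbb F_p[\varpi]$ is infinite, some $\ZZ[\varpi]$-linear combination of these functions generates this algebra. Its characteristic polynomial has coefficients in $\ZZ[\varpi][\fg]$. It specializes to monic polynomials $Q\in\cO[X]$ and $Q'\in\cO'[X]$, say of degree $n$, that agree modulo $\varpi^M$.

Let $b=v(\operatorname{disc}Q)$ and take $M>nb$. Then $v(\operatorname{disc}Q')=b$ as well. Let $\widetilde A$ be the normalization of $A=\cO[X]/(Q)$. The submodule $\varpi^b\widetilde A\subset A$ consists of the elements whose characteristic polynomial has $i$-th coefficient divisible by $\varpi^{ib}$ for all $i$. It is therefore determined by $Q$ modulo $\varpi^M$. Hence so is the discriminant exponent $b-2\length(\widetilde A/A)$. The same description applies to $Q'$.
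\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} for $F$ of characteristic $p$]
Assume that $M>d(\gamma)$. By Lemma \ref{lem:bounded}, each irreducible component of $X_{P,\gamma}$ or $X_{P',\gamma'}$ lies in a translate of a finite union of Schubert varieties whose index set does not depend on $M$. So these components have uniformly bounded diameter in the building. Hence there is a finite subset $\Sigma$ of the affine Weyl group, closed under the Bruhat order and independent of $M$, such that all components through the base points lie in
\[
\mathcal S=\bigcup_{w\in\Sigma}IwP/P\subset\Fl_P
\]
and in its analog $\mathcal S'\subset\Fl_{P'}$, respectively.

Choose $c$ such that $\varpi^c\fg(\cO)\subset\Ad(w)\fp\subset\varpi^{-c}\fg(\cO)$ for all $w\in\Sigma$. The assignment $gP\mapsto\Ad(g)\fp$ maps $\mathcal S$ to the perfect scheme of $\cO$-submodules of $\varpi^{-c}\fg(\cO)/\varpi^c\fg(\cO)$. This map is injective. Indeed, in the simply connected cover of $G$, the stabilizer of $\fp$ contains the parahoric subgroup corresponding to $P$ and no further simple reflection, so it equals that subgroup. Being proper and injective, the map is a closed immersion of perfect schemes.

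Its image is the union of the orbits of the coordinate submodules $\Ad(w)\fp$ under the image of $I$ in $G(\cO/\varpi^{2c})$. The subset $X_{P,\gamma}\cap\mathcal S$ consists of those submodules that contain $\gamma$. For $M\ge2c$, these descriptions are identical over $F$ and $F'$. So
\[
X_{P,\gamma}\cap\mathcal S\cong X_{P',\gamma'}\cap\mathcal S',
\]
and the two affine Springer fibers have the same local dimension at the base point. By the case of characteristic zero and Lemma \ref{lem:close}, this dimension is $\delta(\gamma')=\delta(\gamma)$.
\end{proof}

Density of the regular locus, known in large characteristic \cite{Ngo}, now follows at every prime and every parahoric level.

\begin{cor}
In the situation of Theorem \ref{thm:main}, let $I\subset P$ be an Iwahori subgroup. Then the surjection $X_{I,\gamma}\to X_{P,\gamma}$ has finite fibers over a dense open subset.
\end{cor}

\begin{proof}
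The map is proper, and it is surjective by Lemma \ref{lem:iwahori}. If its fibers had positive dimension over a whole component of $X_{P,\gamma}$, we would have $\dim X_{I,\gamma}>\delta(\gamma)$.
\end{proof}

\end{document}
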